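# Stable minimal surfaces in $\mathbb R^4$ without parabolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete covering stable minimal surface in $\mathbb R^4$ is a holomorphic curve, and that this fails in $\mathbb R^n$ for every $n\ge5$. The positive result follows from the curvature estimate $|K|-|K^\perp|\le C/d^2$, which extends Schoen's estimate to codimension two. For complete oriented surfaces of finite topology in $\mathbb R^4$, we show that ordinary stability already implies holomorphicity, and we characterize finite Morse index. No assumption is made on conformal type, area growth or properness.

## 1. Introduction

Surfaces are connected and immersions are unbranched. A minimal immersion $X:\Sigma\to\mathbb R^n$ is *stable* if the second variation of area is nonnegative for compactly supported variations. It is *covering stable* if its lift to every finite cover is stable. It is *holomorphic* if it is a complex curve for a constant orthogonal complex structure on an even-dimensional affine subspace. Holomorphic curves are covering stable, by Wirtinger's inequality. Micallef [M1] initiated the study of the converse for stable surfaces, and Schoen [S2] proposed it for covering stable surfaces.

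### Previous results

In $\mathbb R^3$, complete two-sided stable minimal surfaces are planes [dCP, FCS, P]. Schoen [S1] proved the corresponding curvature estimate. Fischer-Colbrie [FC] proved that finite index is equivalent to finite total curvature.

In $\mathbb R^4$, Micallef [M1] proved that a complete oriented stable surface is holomorphic if it is **parabolic**. Edelen, Franco Reyna and Minter [EFM] obtained algebraicity under quadratic area growth. Without parabolicity, there are results for certain degenerate Gauss maps; see Shoda [Sh].

In $\mathbb R^n$, following Fraser–Schoen [FS] and Sagman–Thalmaier [ST], Li and Wang [LW] recently proved that complete **parabolic** covering stable surfaces are holomorphic. See [CKM] for another extension of Micallef's theorem to parabolic surfaces in $\mathbb R^n$.

Parabolicity cannot be deduced from stability, since $\mathbb C^2$ contains complete holomorphic curves conformal to the disc.

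### New results

Let $K$ and $K^\perp$ be the Gauss and normal curvatures. A minimal surface in $\mathbb R^4$ satisfies $|K^\perp|\le|K|$, with equality everywhere exactly when it is holomorphic. Let $d(p)\in(0,\infty]$ be the infimum of the lengths of divergent paths starting at $p$.

**Theorem A.** *There is an absolute constant $C$ such that every covering stable minimal immersion $\Sigma\to\mathbb R^4$ satisfies*
$$|K|(p)-|K^\perp|(p)\le \frac{C}{d(p)^2}\qquad\text{for all }p\in\Sigma .$$

For surfaces in $\mathbb R^3$ we have $K^\perp=0$, and this is Schoen's estimate. Holomorphic curves show that $|K|$ alone cannot be bounded.

**Theorem B.** *Every complete covering stable minimal surface in $\mathbb R^4$ is holomorphic. For every $n\ge5$ there is a properly immersed, simply connected, stable minimal surface in $\mathbb R^n$ that is not holomorphic.*

This settles Schoen's question for complete immersed surfaces in every dimension. Branch points must be excluded, even in $\mathbb R^3$ [M2].

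The next two theorems do not involve covers. An *end domain* is a closed, connected, noncompact subsurface $\Omega\subset\Sigma$ with compact smooth boundary. We allow $\Omega=\Sigma$. Write $r$ for the intrinsic distance from a fixed point.

**Theorem C.** *A complete oriented stable minimal immersion $X:\Sigma\to\mathbb R^4$ is holomorphic in each of the following cases.*

* *(a) $\Sigma$ has at least one annular end. This holds if $\Sigma$ has finite topology, or finite genus and countably many ends.*
* *(b) The flux vectors $\int_\gamma *dX$, for $\gamma\in H_1(\Sigma)$, do not span $\mathbb R^4$.*
* *(c) Some end domain is parabolic.*
* *(d) Some end domain $\Omega$ carries a nonconstant holomorphic function $h=O(1+r)$ with $\sup_\Omega|h|>\sup_{\partial\Omega}|h|$, where $\sup_\emptyset=0$.*

Case (c) contains Micallef's theorem. Case (b) covers all degenerate Gauss maps, since a relation $c\cdot\partial X\equiv0$ with $c\in\mathbb C^4\setminus0$ makes every flux orthogonal to $\operatorname{Re}c$ and $\operatorname{Im}c$.

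**Theorem D.** *A complete oriented minimal surface of finite topology in $\mathbb R^4$ has finite Morse index if and only if it is holomorphic or has finite total curvature.*

We do not decide whether ordinary stability suffices for every complete oriented surface of infinite topology in $\mathbb R^4$. A counterexample would have to violate all of (a)–(d).

### Method

The starting point is Stryker's spinor proof of the theorem in $\mathbb R^3$ [St], which builds on Gromov–Lawson [GL]. His idea is that stability makes a twisted Dirac operator coercive, while an index argument on the complete manifold forbids coercivity.

We twist the spinors of $\Sigma$ by a square root of the normal bundle or its dual. If the surface is stable and not holomorphic, both resulting operators are weakly coercive. In place of the relative index theorem we use the principle that allowing a pole raises the index by one. Coercivity produces $L^2$ spinors with one pole, and completeness then leads to a contradiction. Theorem A is a quantitative form of this argument.

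We also use Micallef's device of summing the second variation over constant vectors, and Hörmander's duality method for $\bar\partial$.

## 2. The second variation in spinor form

Let $X:\Sigma\to\mathbb R^4$ be an oriented minimal immersion, so that $\Sigma$ is an open Riemann surface. Fix a holomorphic immersion $z=x+iy:\Sigma\to\mathbb C$, which exists by [GN]. On a plane domain we use the standard coordinate.

Write $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, and use primes for derivatives of holomorphic functions. **Integrals and $L^2$ norms are taken with respect to $dx\,dy$** unless another measure is shown. A dot denotes the complex bilinear product, and $\langle\cdot,\cdot\rangle$ the Hermitian product, linear in the first slot.

The map $\Phi=\partial X$ is holomorphic and nowhere zero, with $\Phi\cdot\Phi=0$. The induced metric is $2|\Phi|^2|dz|^2$. Identify $\mathbb C^4$ unitarily with $\mathbb C^2\otimes\mathbb C^2$ by
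$$w\mapsto\frac1{\sqrt2}\begin{pmatrix}w_1+iw_2&w_3+iw_4\\-w_3+iw_4&w_1-iw_2\end{pmatrix}.$$
With $[\xi,\eta]=\xi_1\eta_2-\xi_2\eta_1$, we have $(\xi\otimes\eta)\cdot(\tilde\xi\otimes\tilde\eta)=[\xi,\tilde\xi][\eta,\tilde\eta]$.

The matrix $\Phi$ has rank one, and holomorphic line bundles on $\Sigma$ are trivial. Hence
$$\Phi=u\otimes v,\qquad u,v:\Sigma\to\mathbb C^2\setminus0\ \text{ holomorphic}.$$
The group $SU(2)\times SU(2)$ acts by rotations of $\mathbb R^4$. Interchanging $u$ and $v$ is a reflection, so every statement below has a mirror version.

Put
$$\alpha=[u,u'],\quad \beta=[v,v'],\quad a=\frac{|\alpha|^2}{|u|^4},\quad b=\frac{|\beta|^2}{|v|^4},\quad \kappa=\partial\log|v|^2 .$$
Then $a=\partial\bar\partial\log|u|^2$ and $b=\bar\partial\kappa$. Define $u^*=(-\bar u_2,\bar u_1)/|u|^2$, and similarly $v^*$. Direct computation gives
$$[u,u^*]=1,\quad\langle u^*,u\rangle=0,\quad |u^*|=\frac1{|u|},\quad \partial u^*=-(\partial\log|u|^2)u^*,\quad\bar\partial u^*=-\frac{\bar\alpha\, u}{|u|^4}.\tag{1}$$

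The complexified normal bundle is spanned by the isotropic holomorphic sections $u^*\otimes v$ and $u\otimes v^*$. Their norms are $|v|/|u|$ and $|u|/|v|$. Thus
$$K=-\frac{a+b}{|\Phi|^2},\qquad |K^\perp|=\frac{|a-b|}{|\Phi|^2},\qquad |K|-|K^\perp|=\frac{2\min(a,b)}{|\Phi|^2}.\tag{2}$$

The immersion is holomorphic exactly when $\Phi$ takes values in a fixed isotropic subspace. This is equivalent to $\alpha\beta\equiv0$. Indeed, $\Phi'\cdot\Phi'=-2\alpha\beta$. Conversely, if $\alpha\equiv0$ or $\beta\equiv0$, then $u$ or $v$ has constant direction.

The area of $X+tV$ is $2\int(|\Phi_t|^4-|\Phi_t\cdot\Phi_t|^2)^{1/2}$, where $\Phi_t=\Phi+t\,\partial V$. Its second derivative at $t=0$ is $4B(V,V)$, where $\nu=\Phi/|\Phi|$ and
$$B(V,W)=\int\bar\partial V\cdot\partial W-(\bar\nu\cdot\bar\partial V)(\nu\cdot\partial W)-(\nu\cdot\partial V)(\bar\nu\cdot\bar\partial W).$$
This form is symmetric and complex bilinear on $C_c^\infty(\Sigma,\mathbb C^4)$. Stability is equivalent to
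$$I(V):=B(V,\bar V)=\int|\bar\partial V|^2-|\bar\nu\cdot\bar\partial V|^2-|\nu\cdot\partial V|^2\ge0,\tag{3}$$
and it implies $|B(V,W)|^2\le I(V)I(W)$. Formula (3) holds in every $\mathbb R^n$.

For scalar functions, set
$$\|\sigma\|_u^2=\int\frac{|\bar\partial\sigma|^2}{|u|^2},\qquad \|\varphi\|_v^2=\int\frac{|\bar\partial\varphi|^2}{|v|^2}.$$
These are the energies of the two twisted Dirac operators. Indeed, the line bundles with pointwise norms $|\sigma|/|u|$ and $|\varphi|/|v|$ have the canonical bundle as their product and the normal line bundle as their quotient. Also set
$$N(s)=\int\big(|\bar\partial s|^2-b|s|^2\big)\frac{|v|^2}{|u|^2},\qquad L(s,\varphi)=\big(\bar\partial s\,(\partial\varphi-\kappa\varphi)-bs\varphi\big)u^* .$$

**Lemma 1.** *If $X$ is stable, then for all $s,\tilde s,\sigma,\varphi\in C_c^\infty(\Sigma)$,*
$$N(s)\ge0,\qquad N(\sigma v_1^*)+N(\sigma v_2^*)=\|\sigma\|_u^2,\tag{4}$$
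$$\Big|\int\frac{\bar\alpha\beta\, s\tilde s}{|u|^4}\Big|^2\le N(s)N(\tilde s),\tag{5}$$
$$\Big|\int L(s,\varphi)\Big|^2\le N(s)\,\|\varphi\|_v^2.\tag{6}$$

*Proof.* Let $V_s=s\,u^*\otimes v$ and $W_t=t\,u\otimes v^*$. By (1),
$$\bar\partial V_s=\bar\partial s\;u^*\otimes v-\frac{\bar\alpha s}{|u|^4}\Phi,\qquad \Phi\cdot\partial V_s=-\Phi'\cdot V_s=\beta s .$$
Hence $I(V_s)=N(s)$. Since $v^*\perp\bar\partial v^*$, we have
$$|\bar\partial(\sigma v^*)|^2=\frac{|\bar\partial\sigma|^2+b|\sigma|^2}{|v|^2},$$
which gives the identity in (4).

Next, $(u^*\otimes v)\cdot\partial V_{\tilde s}=0$. So $B(V_s,V_{\tilde s})=\int\bar\alpha\beta s\tilde s/|u|^4$, and (5) follows.

Finally,
$$(u^*\otimes v)\cdot\partial W_t=-\big(\partial t+t\,\partial\log|u|^2-\kappa t\big),\qquad \bar\nu\cdot\bar\partial W_t=-\frac{\bar\beta t|\Phi|}{|v|^4}.$$
Taking $t=\varphi u_j^*$ gives $B(V_s,W_{\varphi u_j^*})=-\int L(s,\varphi)_j$. The mirror of (4) says that $\sum_jI(W_{\varphi u_j^*})=\|\varphi\|_v^2$. This proves (6). ∎

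**Lemma 2.** *Let $U\subset\Sigma$ be open and $\theta\in C^\infty(U)$. Suppose $|\int\theta s|\le M\|s\|_u$ for all $s\in C_c^\infty(U)$. Then $\bar\partial F=\theta$ has a smooth solution on $U$ with $\int_U|Fu|^2\le M^2$.*

*Proof.* The functional $\bar\partial s\mapsto-\int\theta s$ has norm at most $M$ on a subspace of $L^2(U,|u|^{-2}dx\,dy)$. By the Riesz theorem it equals $\int F\bar\partial s$ for some $F$ with $\int|Fu|^2\le M^2$. Then $\bar\partial F=\theta$ weakly, so $F$ is smooth. ∎

## 3. Proofs of Theorems C and D

**Lemma 3 (coercivity).** *Let $X$ be stable and not holomorphic; completeness is not assumed. For every $\theta\in C_c^\infty(\Sigma)$ there is a constant $C_\theta$ with*
$$\Big|\int\theta\sigma\Big|\le C_\theta\|\sigma\|_u,\qquad\Big|\int\theta\varphi\Big|\le C_\theta\|\varphi\|_v\qquad(\sigma,\varphi\in C_c^\infty(\Sigma)).\tag{7}$$
*For every $p\in\Sigma$ there are meromorphic functions $F,G$, each having a simple pole of residue $1$ at $p$ and no other pole, such that $Fu$ and $Gv$ are in $L^2$ away from $p$.*

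*Proof.* The zeros of $\alpha\beta$ are isolated. Suppose first that $\theta$ vanishes near them, and put $s=\theta|u|^4/(\bar\alpha\beta)$. Apply (5) to the pairs $(\sigma v_2^*,v_1s)$ and $(\sigma v_1^*,v_2s)$, and subtract. Since $v_1v_2^*-v_2v_1^*=1$, the first inequality in (7) follows from (4).

For general $\theta$, solve $\bar\partial k=\theta$ near the finitely many zeros in $\operatorname{supp}\theta$ and cut off. This gives $k\in C_c^\infty$ such that $\theta-\bar\partial k$ vanishes near every zero. The remaining term satisfies $|\int\sigma\bar\partial k|\le\|ku\|_{L^2}\|\sigma\|_u$. The second inequality in (7) is the mirror of the first.

Let $\chi$ be a cutoff supported in a coordinate disc about $p$ and equal to $1$ near $p$. By (7) and Lemma 2, there is $F_0$ with $\bar\partial F_0=\bar\partial\chi/(z-z(p))$ and $F_0u\in L^2$. Put $F=\chi/(z-z(p))-F_0$. The function $G$ is constructed symmetrically. ∎

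A *cutoff sequence* is a sequence of smooth compactly supported functions that eventually equal $1$ on each compact set. An end domain is *parabolic* if it has a cutoff sequence whose Dirichlet integrals tend to zero.

If $\Sigma$ is complete, it has a cutoff sequence $\chi_j$ with $\nabla\chi_j$ supported in $\{j\le r\le3j\}$ and $|\nabla\chi_j|\le1/j$. In our notation this gives
$$|\bar\partial\chi_j|\le|u||v|/j.\tag{8}$$

**Lemma 4 (improved decay).** *Let $X$ be complete, stable and not holomorphic. Let $f$ be smooth, with $\bar\partial f$ compactly supported. Suppose that some cutoff sequence $\eta_j$ satisfies $\int|f\bar\partial\eta_j|^2/|v|^2\to0$. Then $fu\in L^2$.*

*Proof.* By (7) and Lemma 2, there is $f_0$ with $\bar\partial f_0=\bar\partial f$ and $f_0u\in L^2$. Put $\varphi_j=\eta_jf-\chi_jf_0$. For large $j$,
$$\bar\partial\varphi_j=f\bar\partial\eta_j-f_0\bar\partial\chi_j .$$
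The hypothesis and (8) give $\|\varphi_j\|_v\to0$. By (7), $\int\theta(f-f_0)=0$ for every $\theta\in C_c^\infty$. Hence $f=f_0$. ∎

### Proof of Theorem C

Suppose that $X$ is not holomorphic. Given an end domain $\Omega$, let $\zeta$ be a smooth function that vanishes outside $\Omega$ and equals $1$ on $\Omega$ outside a compact set.

**(c)** Extend the parabolic cutoffs to the rest of $\Sigma$ using $\chi_j$. Lemma 4 then applies to $f=\zeta v_1$ and $f=\zeta v_2$. It gives $\int\zeta^2|u|^2|v|^2<\infty$, so $\Omega$ has finite area. But $\Omega$ contains infinitely many disjoint intrinsic unit balls, each of area at least $\pi$ by the monotonicity formula. This is a contradiction.

**(d)** Choose an interior point $p\in\Omega$ with $h'(p)\ne0$ and $|h(p)|>\sup_{\partial\Omega}|h|$. Take $F,G$ from Lemma 3, and choose $\zeta$ to vanish near $p$ and near $\partial\Omega$.

We claim that $\zeta h^kFu\in L^2$ for all $k\ge0$. This holds for $k=0$. If it holds for $k$, then (8) and the growth bound on $h$ give
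$$\int\frac{|\zeta h^{k+1}F\,\bar\partial\chi_j|^2}{|v|^2}\le C\int_{\{r\ge j\}}|\zeta h^kFu|^2\longrightarrow0 .$$
Lemma 4 now gives the claim for $k+1$.

Let $\omega_k=h^kFG\,dz$. By (8), the claim and Cauchy–Schwarz, $\int_\Omega d\chi_j\wedge\omega_k\to0$ as $j\to\infty$. Stokes' theorem therefore gives
$$\frac1{2\pi i}\int_{\partial\Omega}\omega_k=\operatorname{Res}_p\omega_k=k\,h(p)^{k-1}h'(p)+c\,h(p)^k,$$
where $c$ is independent of $k$. Divide by $h(p)^k$ and let $k\to\infty$. The left side tends to zero and the right side is unbounded, a contradiction.

**(a)** An annular end has a representative conformal to $\{1\le|w|<R\}$ with $R\le\infty$. If $R=\infty$, apply (c). If $R<\infty$, apply (d) with $h=w$.

**(b)** Choose a unit vector $e$ orthogonal to all fluxes. Then $h=\int e\cdot(dX+i*dX)$ is single-valued, holomorphic and Lipschitz. If $h$ is nonconstant, apply (d) with $\Omega=\Sigma$. If $h$ is constant, then $X$ lies in a hyperplane, so it is a plane by [dCP, FCS, P]. ∎

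### Proof of Theorem D

Suppose that $X$ has finite index and is not holomorphic. Then $X$ is stable outside a compact set, since otherwise there would be infinitely many negative variations with disjoint supports. Each end thus has a stable representative $\{1\le|z|<R\}$. By analyticity, $X$ is not holomorphic on it.

Apply Lemma 3 to the open annulus to obtain $F$ and $G$ with pole $p$. Fix $r_1\in(|p|,R)$.

Suppose $R<\infty$. Then $z^k$ is bounded on the annulus for every $k\in\mathbb Z$. Stokes' theorem on $\{r_1\le|z|<R\}$, with the cutoffs (8), gives
$$\int_{|z|=r_1}z^kFG\,dz=0\qquad(k\in\mathbb Z).$$
Hence $FG\equiv0$, which is false.

So $R=\infty$. The holomorphic maps $Fu$ and $Gv$ are square integrable near $\infty$, so they extend holomorphically across $\infty$. The maps to $\mathbb{CP}^1$ defined by $u$ and $v$ therefore extend as well. Thus $a+b$ is integrable near $\infty$, and (2) shows that the end has finite total curvature. There are finitely many ends, so $\Sigma$ has finite total curvature.

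The converse is known, and we recall the argument. Holomorphic curves are stable. If the total curvature is finite, then $\Sigma$ is conformally a punctured compact surface over which the Gauss map extends [CO]. In particular, $K\,dA$ extends smoothly. The second variation of a normal field $V$ is at least $\int(|dV|^2+4K|V|^2)\,dA$. This form has finite index on $\mathbb R^4$-valued functions on the compact surface. ∎

## 4. Proof of Theorem A

The fundamental group of an open surface is free, hence residually finite. So every compact subset of the universal cover projects injectively to some finite cover. The universal cover of a covering stable surface is therefore stable.

Passing to the universal cover does not decrease $d$. If that cover is conformally $\mathbb C$, exhaust it by discs. It thus suffices to treat a stable immersion of the unit disc $D$, with $p=0$.

After a rotation and a dilation we may assume $u(0)=v(0)=(1,0)$. Put
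$$m=\min(|\alpha(0)|,|\beta(0)|).$$
We may assume $m>0$. By (2), we must prove $d(0)\lesssim1/m$. In this section $\lesssim$, $O(\cdot)$ and "bounded" refer to absolute constants, and $D_t=\{|z|<t\}$.

### Step 1. One of the two Gauss maps is controlled near $0$

We first show that
$$|\nu(w_1)\cdot\nu(w_2)|\lesssim|w_1-w_2|^2\qquad(w_1,w_2\in D_{1/4}).\tag{9}$$
The test fields are smoothed versions of fields with a pole; compare [ST, LW].

Let $w_1\ne w_2$. Let $\delta_1,\delta_2\ge0$ be smooth functions of integral $1$, with disjoint supports in $D_{1/4}$ near $w_1$ and $w_2$. Fix $\eta\in C_c^\infty(D)$ equal to $1$ on $D_{1/2}$, and set
$$V_j(z)=\frac{\eta(z)}\pi\int\frac{\delta_j(w)\nu(w)}{z-w}\,d^2w .$$
On $D_{1/2}$ we have $\bar\partial V_j=\delta_j\nu$, so the integrand of $I(V_j)$ is nonpositive there. Outside $D_{1/2}$, the derivatives of $V_j$ are bounded. Hence $I(V_j)\lesssim1$, and so $|B(V_1,V_2)|\lesssim1$.

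On $D_{1/2}$ the first two terms in the integrand of $B(V_1,V_2)$ cancel. It follows that $|\int\delta_2\,\nu\cdot\partial V_1|\lesssim1$. Letting $\delta_j$ concentrate at $w_j$ proves (9).

The left side of (9) equals $d_u(w_1,w_2)\,d_v(w_1,w_2)$, where
$$d_u(w_1,w_2)=\frac{|[u(w_1),u(w_2)]|}{|u(w_1)||u(w_2)|}$$
is the chordal distance in $\mathbb{CP}^1$, and $d_v$ is defined likewise. Fix an absolute $\rho\le1/32$ such that $d_ud_v\le1/16$ on $D_{8\rho}\times D_{8\rho}$.

Then one of $d_u(0,\cdot)$ and $d_v(0,\cdot)$ is at most $1/2$ throughout $D_{8\rho}$. Otherwise, choose $w_1,w_2$ with $d_u(0,w_1)>1/2$ and $d_v(0,w_2)>1/2$. Then $d_v(0,w_1)<1/8$ and $d_u(0,w_2)<1/8$. By the triangle inequality, both $d_u(w_1,w_2)$ and $d_v(w_1,w_2)$ exceed $3/8$, a contradiction.

By symmetry, assume $d_v(0,\cdot)\le1/2$. Then $v_1\ne0$ on $D_{8\rho}$, and $g=v_2/v_1$ satisfies $|g|\le1$ and $g(0)=0$.

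For any nowhere zero holomorphic $k$, all integrands in Lemma 1 are invariant under
$$(u,v,\sigma,\varphi,s,\tilde s)\mapsto(ku,\ v/k,\ k\sigma,\ \varphi/k,\ k^2s,\ k^2\tilde s).$$
So in Steps 2–4 we may compute on $U=D_{4\rho}$ in the trivialization $v=(1,g)$. The values at $0$ of $u,v,\sigma,\varphi,\alpha,\beta$ are unchanged, because $v_1(0)=1$. Cauchy's estimates give, on $U$,
$$1\le|v|^2\le2,\qquad |g|\lesssim|z|,\qquad|\kappa|\lesssim1,\qquad b\lesssim|\beta|=|g'|\lesssim1 .$$
Together with $N\ge0$, this gives
$$N(s)\le2\|s\|_u^2,\qquad\int\frac{b|s|^2}{|u|^2}\le2\|s\|_u^2\qquad(s\in C_c^\infty(U)).\tag{10}$$
No bound on $u$ will be needed.

Let $\mathcal T$ be the space of functions in $C_c^\infty(D)$ that are holomorphic on $U$. **In Steps 2–4, fix $\sigma,\varphi\in\mathcal T$ with $\|\sigma\|_u\le1$ and $\|\varphi\|_v\le1$.** The functions $z\sigma$ and $z\varphi$ satisfy the same conditions. Our aim is to prove $|\sigma(0)\varphi(0)|\lesssim1/m$.

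### Step 2. Estimates for $\sigma$

We claim that
$$\int_{D_{3\rho}}\frac{|\beta\sigma|^2}{|u|^2}\lesssim1,\qquad|\beta(0)\sigma(0)|\lesssim1.\tag{11}$$

Put $Y=\bar\beta\sigma u^*$. On $U$ we have $v_1^*=-\bar g/|v|^2$ and $\kappa=\beta\bar g/|v|^2$. Hence, for $\zeta\in C_c^\infty(U)$,
$$L(\sigma v_1^*,|v|^4\zeta)=-Y\,\partial\zeta .$$
Apply (4) and (6), first with $\sigma$ and then with $z\sigma$, to get
$$\Big|\int Y\partial\zeta\Big|+\Big|\int zY\partial\zeta\Big|\lesssim\|\zeta\|_{H^1}.$$
Since $\zeta=\partial(z\zeta)-z\partial\zeta$, we also have $|\int Y\zeta|\lesssim\|\zeta\|_{H^1}$.

Fix $\chi_0\in C_c^\infty(U)$ equal to $1$ on $D_{3\rho}$. Both $\chi_0Y$ and $\partial(\chi_0Y)$ are then bounded in $H^{-1}(\mathbb C)$. By Plancherel's theorem, $\chi_0Y$ is bounded in $L^2$. This is the first estimate in (11).

For $s\in C_c^\infty(U)$, apply (5) to $(\sigma v_2^*,v_1s)$ and $(\sigma v_1^*,v_2s)$, and subtract. By (4) and (10),
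$$\Big|\int\frac{\bar\alpha\beta\sigma s}{|u|^4}\Big|\lesssim\|s\|_u .$$
Lemma 2 gives $F$ with $\bar\partial F=\bar\alpha\beta\sigma/|u|^4$ and $\int_U|Fu|^2\lesssim1$. By (1), the vector function
$$Z=\beta\sigma u^*+Fu$$
is holomorphic. It is bounded in $L^2(D_{3\rho})$, so $|Z(0)|\lesssim1$. Since $[u,Z]=\beta\sigma$, the second estimate follows.

### Step 3. Estimates for $\varphi$

We claim that
$$|\varphi(0)|\lesssim1+1/|\alpha(0)|.\tag{12}$$

Since $\varphi$ is holomorphic on $U$, we have there
$$L(s,\varphi)=\bar\partial\big(s(\varphi'-\kappa\varphi)\big)u^*.\tag{13}$$
In particular, $L(s,z\varphi)-L(zs,\varphi)=\bar\partial s\,\varphi u^*$. By (6) and (10),
$$\Big|\int\bar\partial s\,\varphi u^*\Big|\lesssim\|s\|_u\qquad(s\in C_c^\infty(U)).$$
Also $\|\kappa s\|_u\lesssim\|s\|_u$, by (10). Since
$$\bar\partial s\,\varphi'u^*=L(s,\varphi)+\bar\partial(\kappa s)\,\varphi u^*,$$
we obtain $|\int\bar\partial s\,\varphi'u^*|\lesssim\|s\|_u$ as well.

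Apply Lemma 2 to the components of $\bar\partial(\varphi u^*)$ and $\bar\partial(\varphi'u^*)$. This yields holomorphic maps $h_0,h_1:U\to\mathbb C^2$ with
$$\int_U|u|^2\big(|h_0-\varphi u^*|^2+|h_1-\varphi'u^*|^2\big)\lesssim1.\tag{14}$$
By (1) and (14), the four functions
$$n_0=\langle h_0,u\rangle,\quad n_1=\langle h_1,u\rangle,\quad e_0=[u,h_0]-\varphi,\quad e_1=[u,h_1]-\varphi'$$
are bounded in $L^2(U)$. The functions $e_0,e_1$ are holomorphic, so $e_0$, $e_0'$ and $e_1$ are pointwise bounded on $D_{3\rho}$. In particular,
$$[u,h_0](0)=\varphi(0)+O(1).\tag{15}$$

On $\mathbb C^2\otimes\mathbb C^2$, define the linear functional $\tau(\xi\otimes\eta)=[\xi,\eta]$ and the indefinite Hermitian form
$$\{H,\tilde H\}=\langle H,\tilde H\rangle-\tau(H)\overline{\tau(\tilde H)}.$$
Let $H_j=u\otimes h_j$. Lagrange's identity gives $\{H_i,H_j\}=n_i\bar n_j$.

The map $T=H_0'-H_1$ is holomorphic, and $\tau(T)=e_0'-e_1$. Expanding $\{T,T\}$ and using that $H_0,H_1$ are holomorphic, we find
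$$|T|^2=\partial\bar\partial|n_0|^2-2\operatorname{Re}\bar\partial(n_1\bar n_0)+|n_1|^2+|e_0'-e_1|^2 .$$
Integrate against a fixed nonnegative cutoff supported in $D_{3\rho}$ and equal to $1$ on $D_\rho$. Moving the derivatives onto the cutoff shows that $T$ is bounded in $L^2(D_\rho)$. Hence $|T(0)|\lesssim1$.

Now $T=u'\otimes h_0+u\otimes(h_0'-h_1)$. Applying $[u,\cdot]$ to the first factor gives $\alpha h_0$. Thus $|\alpha(0)||h_0(0)|\lesssim1$, and (12) follows from (15).

### Step 4. The product estimate

We claim that
$$|\sigma(0)\varphi(0)|\lesssim1+|\sigma(0)|+|\varphi(0)|.\tag{16}$$

For functions $f_1,f_2$, let $\ell(f_1,f_2)$ be the second component of $L(f_1v_2^*,f_2)$. By (4) and (6),
$$\Big|\int\ell(f_1,f_2)\Big|\le\|f_1\|_u\|f_2\|_v\qquad(f_1,f_2\in C_c^\infty(D)).$$
The definition of $L$ gives the pointwise identity
$$\ell(z\sigma,\varphi/z)+\ell(\sigma/z,z\varphi)=2\ell(\sigma,\varphi)\qquad\text{on }D\setminus0.\tag{17}$$
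In this step all derivatives and integrals are taken on $D\setminus0$.

Fix $\chi\in C_c^\infty(D_{3\rho})$ equal to $1$ on $D_\rho$. The functions
$$\tilde\sigma=\frac{\sigma-\sigma(0)\chi u_1}{z},\qquad\tilde\varphi=\frac{\varphi-\varphi(0)\chi v_1}{z}$$
extend smoothly across $0$. Since $|u_1|\le|u|$ and $|v_1|\le|v|$, they satisfy $\|\tilde\sigma\|_u\lesssim1+|\sigma(0)|$ and $\|\tilde\varphi\|_v\lesssim1+|\varphi(0)|$. Integrating (17) gives
$$|\varphi(0)A_1+\sigma(0)A_2|\lesssim1+|\sigma(0)|+|\varphi(0)|,\tag{18}$$
where
$$A_1=\int\ell(z\sigma,\chi v_1/z),\qquad A_2=\int\ell(\chi u_1/z,z\varphi).$$

*The term $A_1$.* On $U$ we have $v_1=1$, $v_2^*=|v|^{-2}$ and $|\bar\partial v_2^*|=|g\beta|/|v|^4\lesssim|z||\beta|$. Hence
$$|\bar\partial(z\sigma v_2^*)|\lesssim|z|^2|\beta\sigma|,\qquad|(\partial-\kappa)(\chi/z)|\lesssim|z|^{-2}.$$
Since also $b\lesssim|\beta|$, the integrand of $A_1$ is $O(|\beta\sigma|/|u|)$. By (11), $A_1=O(1)$.

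*The term $A_2$.* Put $S_1=\chi u_1/|v|^2$ and $S_0=S_1/z-\kappa S_1$. By (13), applied to $z\varphi$, the number $A_2$ is the second component of
$$\int\bar\partial S_0\,\varphi u^*+\bar\partial S_1\,\varphi'u^* .$$
We have $|\bar\partial S_1|\lesssim|z||u|$, and therefore $|\bar\partial S_0|\lesssim|u|$. By (14), replacing $\varphi u^*$ and $\varphi'u^*$ by $h_0$ and $h_1$ changes the integral by $O(1)$.

The functions $S_1$ and $zS_0$ are smooth and compactly supported, and $zS_0=1$ at $0$. The Cauchy–Pompeiu formula gives
$$\int\bar\partial S_1\,h_1=0,\qquad\int\bar\partial S_0\,h_0=\int\frac{\bar\partial(zS_0h_0)}{z}=-\pi h_0(0).$$
The second component of $h_0(0)$ is $[u,h_0](0)$. So $A_2=-\pi\varphi(0)+O(1)$, by (15). Substituting into (18) proves (16).

Since $m\le|\beta(0)|\lesssim1$, the estimates (11), (12) and (16) give $|\sigma(0)\varphi(0)|\lesssim1/m$. Define
$$M_u=\sup\{|\sigma(0)|:\sigma\in\mathcal T,\ \|\sigma\|_u\le1\},$$
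and define $M_v$ likewise. Both are finite by (11) and (12), and we have proved
$$M_uM_v\lesssim1/m.\tag{19}$$

### Step 5. Spinors with a pole bound the distance

Return to the global trivialization, and let $\mathcal A=D\setminus\overline U$. By the Riesz theorem there is a function $F$ on $\mathcal A$ with
$$\int_{\mathcal A}|Fu|^2\le M_u^2,\qquad\sigma(0)=\int_{\mathcal A}F\,\bar\partial\sigma\quad(\sigma\in\mathcal T).$$
Testing with $\sigma\in C_c^\infty(\mathcal A)$ shows that $F$ is holomorphic. Testing with $z^k$, $k\ge0$, times a radial cutoff equal to $1$ near $\overline U$ shows that the principal part of its Laurent series is $-1/(\pi z)$.

So $f=-\pi zF$ extends holomorphically to $D$, with $f(0)=1$. The mean value inequality at points of $\{|z|=1/2\}$ and the maximum principle give $|fu|\lesssim M_u$ on $D_{1/2}$.

In the same way there is a holomorphic $\tilde f$ with $\tilde f(0)=1$, $\int_{\mathcal A}|\tilde fv|^2\lesssim M_v^2$, and $|\tilde fv|\lesssim M_v$ on $D_{1/2}$. Therefore
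$$\int_D\frac{|f\tilde f||u||v|}{|z|}\lesssim M_uM_v .$$

Let $0<t<d(0)$, and let $r$ be the intrinsic distance from $0$. The Lipschitz function $\psi=(1-r/t)_+$ has compact support in $D$ and satisfies $|\bar\partial\psi|\le|u||v|/t$. By the Cauchy–Pompeiu formula and (19),
$$1=\Big|\frac1\pi\int_D\frac{f\tilde f\,\bar\partial\psi}{z}\Big|\lesssim\frac{M_uM_v}{t}\lesssim\frac1{mt}.$$
Hence $d(0)\lesssim1/m$. ∎

## 5. Proof of Theorem B

Let $X:\Sigma\to\mathbb R^4$ be complete and covering stable. Then $d\equiv\infty$, so Theorem A and (2) give $\alpha\beta\equiv0$ on the universal cover. Thus a constant orthogonal complex structure preserves every tangent plane. It induces a complex structure on $\Sigma$ for which $X$ is holomorphic.

For the counterexample it suffices to take $n=5$, because by (3) stability is preserved under $\mathbb R^5\subset\mathbb R^n$.

There is a proper harmonic map $D\to\mathbb R^2$ [FG]. Write it as $(\operatorname{Re}h,\operatorname{Re}k)$, with $h,k$ holomorphic. Neither function is constant, since by the maximum principle a single harmonic function on $D$ cannot be proper. Replacing $h$ by $h+\varepsilon z$ for a generic $\varepsilon$, we may assume that $h'$ and $k'$ have no common zero. This preserves properness. Set
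$$\Psi=\big(1-z^2,\ i(1+z^2),\ 2z\big),\qquad X=\Big(\operatorname{Re}\int\frac{k'\,\Psi}{1-z^2}\,dz,\ \operatorname{Re}h,\ \operatorname{Im}h\Big):D\to\mathbb R^3\times\mathbb R^2 .$$
Then $\Phi=\partial X$ is holomorphic, null and nowhere zero, so $X$ is a minimal immersion. Its first coordinate is $\operatorname{Re}k$ plus a constant. Hence $X$ is proper, and therefore complete.

Let $\nu_1=\Psi/|\Psi|$ and $\nu_2=(1,-i)/\sqrt2$. At each point, $\nu=(c_1\nu_1,c_2\nu_2)$ with $|c_1|^2+|c_2|^2=1$. Applying Cauchy–Schwarz to the two negative terms in (3) gives
$$I(V_1,V_2)\ge I_1(V_1)+I_2(V_2),$$
where $I_j$ is the form (3) built from $\nu_j$.

Here $I_2$ is the second variation form of a plane. The form $I_1$ is that of Enneper's surface over $D$, whose Gauss image lies in an open hemisphere, so that it has a positive Jacobi field. Both forms are nonnegative. Thus $X$ is stable, and it is covering stable because $D$ is simply connected.

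Finally, $\Psi(z)\cdot\Psi(w)=-2(z-w)^2$ and $k'\not\equiv0$, so $\Phi(z)\cdot\Phi(w)\not\equiv0$. The values of $\Phi$ therefore lie in no isotropic subspace, and $X$ is not holomorphic. ∎
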